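# Entropy dissipation is concentrated on shocks in up to five space dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that bounded entropy solutions of scalar conservation laws with smooth nondegenerate flux dissipate entropy only on their rectifiable jump set, in every space dimension $n\le5$. This concentration conjecture was open for all $n\ge2$. The theorem allows a bounded source, and in that generality it is sharp: we give a counterexample for every $n\ge6$. For quasi-solutions we disprove concentration for every $n\ge2$.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$ be open, $d\ge2$, $A\in C^\infty(\mathbb R;\mathbb R^d)$ and $a=A'$. We study
$$\operatorname{div}A(u)=g,\qquad u,g\in L^\infty(\Omega).\tag{1}$$
The equation $\partial_tu+\operatorname{div}_xf(u)=g$ in $n$ space dimensions is the case $d=n+1$, $A(v)=(v,f(v))$. We assume:

**(H)** For every $v$, the vectors $a(v),a'(v),a''(v),\dots$ span $\mathbb R^d$.

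For smooth fluxes this is equivalent to the nondegeneracy condition of Lions, Perthame and Tadmor [LPT]; see [S]. The model is the multidimensional Burgers flux $A^0(v)=(v,v^2/2!,\dots,v^d/d!)$.

A function $u$ is an *entropy solution* if $\mu^\eta:=\eta'(u)g-\operatorname{div}q(u)\ge0$ for all convex $\eta\in C^2$, where $q'=\eta'a$. Write $\mu$ for the measure given by $\eta(v)=v^2/2$, and put
$$J=\{x:\ \limsup_{r\to0}r^{1-d}\mu(B_r(x))>0\}.$$

With a geometric theory of such equations in view, Ambrosio, Crippa and LeFloch [ACL] decomposed positive, boundaryless, integer rectifiable currents of codimension one into graphs of $BV$ functions. For a $BV$ solution, Vol'pert's chain rule shows that entropy is dissipated only at the vertical part of the graph, that is, on shocks. Solutions with bounded data need not be $BV$, so their graphs can have infinite mass. The *concentration conjecture* [DOW, COW, S] asserts that nevertheless $\mu(\Omega\setminus J)=0$.

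**Previous results.**

- De Lellis, Otto and Westdickenberg [DOW] proved that $J$ is countably $(d-1)$-rectifiable, that $u$ has strong traces $u^\pm$ on it, and that the restriction of $\operatorname{div}q(u)$ to $J$ is $(q(u^+)-q(u^-))\cdot\nu\,\mathcal H^{d-1}$. With $J$ defined by the total variation of the kinetic measure, their theorem covers *quasi-solutions*: bounded functions for which $\operatorname{div}q(u)$ is a locally finite measure for every convex $\eta$.
- For $n=1$, concentration is due to De Lellis and Rivière [DR] and Bianchini and Marconi [BM]. It was extended to signed entropy production by Marconi [M1], and to quasi-solutions by Ancona, Marconi and Talamini [AMT].
- For $n\ge2$ and $g=0$, continuous entropy solutions do not dissipate [BBM, S]. Silvestre [S] proved that $u$ is continuous off $J$ and that $\mu$ vanishes off the *closure* of $J$. However, $J$ can be dense. The multidimensional question is recorded as open in [AMT].

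**New results.**

**Theorem 1.** *Let $d\le6$ and assume (H). Every entropy solution of (1) satisfies $\mu(\Omega\setminus J)=0$. Consequently, for every $\eta\in C^2$,*
$$\operatorname{div}q(u)=\eta'(u)\,g+(q(u^+)-q(u^-))\cdot\nu\ \mathcal H^{d-1}\llcorner J .$$

**Theorem 2.** *Let $d\ge7$, $A=A^0$ and $\varepsilon>0$. There are an entropy solution of (1) on $\mathbb R^d$ with $\|g\|_\infty\le\varepsilon$, and a compact set $K$ of continuity points of $u$, such that $K\cap J=\emptyset$ and $\mu(K)>0$.*

**Theorem 3.** *Let $d\ge3$ and $A=A^0$. There is a quasi-solution whose entropy production charges a compact set of continuity points. It is therefore not concentrated on the jump set.*

Both counterexamples have a source, which in Theorem 3 is a measure. We do not settle the source-free problem for entropy solutions with $n\ge6$, or for non-entropic solutions with $n\ge2$.

**Idea of the proof.** For $A=A^0$, the dissipation of a planar shock, as a function of the level $v$, is a nonnegative polynomial of degree at most $d$ between the two states. A layer that looks like a shock at one scale can split into weaker shocks at a finer scale only near a double zero of this polynomial. As the scale decreases, the polynomial evolves as a martingale. In degree at most six the splitting stops with positive probability, which produces true shocks. In degree seven it can continue forever.

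## 2. Preliminaries

Write $G=\|g\|_\infty$ and let $\operatorname{osc}$ denote essential oscillation. Let $\overline u,\underline u$ be the essential upper and lower limits of $u$, and $[u]=\overline u-\underline u$. At a *continuity point*, where $[u](x)=0$, the symbol $u(x)$ denotes their common value.

Put
$$\chi_v=\mathbf 1_{\{u>v\}},\qquad \sigma_v=-\operatorname{div}\big[(A(u)-A(v))\chi_v\big],\qquad \mu_v=\sigma_v+g\chi_v .$$
The entropy inequalities give the kinetic formulation [LPT]:
$$\mu_v\ge0\ \text{ for all }v,\qquad \mu^\eta=\int\eta''(v)\mu_v\,dv,\qquad \partial_v\sigma_v=a(v)\cdot\nabla\chi_v .\tag{2}$$
The measure $\mu_v$ vanishes on any open set where $\chi_v$ is a.e. constant. For test functions $\zeta\ge0$,
$$\int\zeta\,d\mu_v+\int\zeta\,d|\sigma_v|\le C\int\chi_v\,(|\nabla\zeta|+G\zeta).\tag{3}$$
Let $|u|\le M$. By (H) and Taylor's formula there are $c>0$ and $N\ge1$ with
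$$\max_I|\xi\cdot a|\ge c|I|^N\quad\text{for all }|\xi|=1\text{ and all intervals }I\subset[-M-1,M+1].\tag{4}$$
Constants in this section depend only on $d$, $M$, the constants in (4), and bounds for $\|A\|_{C^3}$ and $G$. They are thus uniform under blow-up.

Let $\xi_1,\xi_2,\dots$ be independent random vectors with a common smooth density, positive in $B_1$ and zero outside. Let $\rho$ be the density of $\sum_j2^{-j}\xi_j$. It too is smooth, positive in $B_1$ and zero outside. Put $\rho_r=r^{-d}\rho(\cdot/r)$.

For $g=0$ the next lemma follows from [S] and velocity averaging. We prove it with a source, using chains of free transports as in [M2].

**Lemma 4.** *There is $s\in(0,1)$ such that every entropy solution on $B_2$ satisfies:*

*(a) $\|u-k\|_{L^\infty(B_1)}\le C\|u-k\|_{L^1(B_2)}^s$ for $|k|\le M$;*

*(b) $\int_{B_1}\operatorname{osc}_{B_r(x)}u\,dx\le Cr^s$ for $r\le1$.*

*Proof.* Fix $1\le R<R+2b\le2$ and levels $k<k+\delta$ with $\delta\le1/2$. Put $V(k,R)=|\{u>k\}\cap B_R|$. By (3),
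$$\Sigma:=\sup_{k\le v\le k+\delta}|\sigma_v|(B_{R+b})\le Cb^{-1}V(k,R+2b).$$
We claim that, for some fixed $m$ and all $r\le c\delta^mb$,
$$\int_{B_R}(\chi_{k+\delta}-\rho_r*\chi_k)^+\le C\delta^{-m}r\,\Sigma.\tag{5}$$

Using (4) successively in $d$ separated subintervals of $(k,k+\delta)$, choose $v_1>\dots>v_d$ with $|\det(a(v_1),\dots,a(v_d))|\ge c\delta^{Nd}$. This persists on a cube of $d$-tuples of side $c'\delta^{Nd}$. For $|h|\le r$ write $h=\sum t_ia(v_i)$. The $t_i$ and their first derivatives in $(v_1,\dots,v_d)$ are bounded by $r$ times a fixed power of $1/\delta$.

Set $x_i=x+\sum_{j\le i}t_ja(v_j)$, $F(x,v)=\rho_r*\chi_v(x)$ and $S(x,v)=\rho_r*\sigma_v(x)$. Since $F$ is nonincreasing in $v$,
$$\begin{aligned}F(x,k+\delta)-F(x+h,k)&\le\sum_i\big[F(x_{i-1},v_i)-F(x_i,v_i)\big]\\&=-\sum_it_i\int_0^1(\partial_vS)\big(x_{i-1}+\tau t_ia(v_i),v_i\big)\,d\tau .\end{aligned}\tag{6}$$
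Average against a smooth bump on the cube and integrate the $i$-th term by parts in $v_i$. On $B_{R+b/2}$ we have $\|S(\cdot,v)\|_{L^1}+r\|\nabla S(\cdot,v)\|_{L^1}\le C\Sigma$. So the positive part of the left side has $L^1(B_R)$ norm at most $C\delta^{-m}r\Sigma$. Averaging over $h=-r\xi_1$ gives
$$\int_{B_R}(\rho_r*\chi_{k+\delta}-\rho_{2r}*\chi_k)^+\le C\delta^{-m}r\,\Sigma .$$
Sum this over the radii $2^{-j}r$, $j\ge1$, with level increments proportional to $2^{-j/(2m)}$ and of total size $\delta$. This proves (5).

For (a), take $r^d=2\|\rho\|_\infty V(k,R+2b)$, so that $\rho_r*\chi_k\le1/2$ in (5). We get
$$V(k+\delta,R)\le C\delta^{-m}b^{-1}V(k,R+2b)^{1+1/d}.$$
If $r>c\delta^mb$, this inequality holds trivially. De Giorgi's iteration now shows that $V(k,2)\le c\delta^{md}$ implies $V(k+\delta,1)=0$. Chebyshev's inequality, and the same argument for $-u$, give (a).

For (b), integrate (5) in $k$ to obtain $\int_{B_{3/2}}(u-\rho_r*u)^+\le C(\delta+\delta^{-m}r)$. Also $\int_{B_{3/2}}(u-\rho_r*u)=O(r)$. Hence $\|u-\rho_r*u\|_{L^1(B_{3/2})}\le Cr^{s'}$ for some $s'\in(0,1)$. Comparing with $\rho_{\sqrt r}*u$ gives $\|u(\cdot+h)-u\|_{L^1(B_1)}\le Cr^{s'/2}$ for small $r$ and $|h|\le2r$. Now apply (a) on $B_{2r}(x)$ with $k=u(x)$, use Jensen's inequality, and decrease $s$. ∎

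**Lemma 5.** *Let $u_j$ be entropy solutions on a ball $B$, with uniform constants. Suppose their fluxes converge to $A$ in $C^2$, their sources tend to $0$ in $L^\infty$, and their total dissipations on $B$ tend to $0$. Then a subsequence converges in $L^\infty_{\rm loc}$ to a continuous function $U$ with the following property.*

*If a polygonal path in $B$ has successive sides parallel to $a(v_1),\dots,a(v_d)$, where $v_1>\dots>v_d$, and $U>v_1$ at its start, then $U\ge v_d$ at its end.*

*Proof.* Lemma 4(b) gives an $L^1_{\rm loc}$ limit $U$. For this limit $\sigma_v=0$ for all $v$, so $a(v)\cdot\nabla\mathbf 1_{\{U>v\}}=0$ for all $v$. By (6), locally $\mathbf 1_{\{U>k+\delta\}}(x)\le\mathbf 1_{\{U>k\}}(x+h)$ a.e., whenever $|h|$ is small in terms of $\delta$. Thus $U$ is continuous. The path property follows one side at a time. Lemma 4(a), on small balls, upgrades the convergence. ∎

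**Corollary 6.** *We have $\{[u]>0\}\subset J$. For a solution on $B_8$, $\ell>0$ and $r\le2$,*
$$|\{x\in B_1:\operatorname{osc}_{B_r(x)}u\ge\ell\}|\le C(\ell)\,r .\tag{7}$$

*Proof.* There is $c=c(\ell)>0$ such that $\operatorname{osc}_{B_r(x)}u\ge\ell$, $r\le c^2$ and $B_{r/c}(x)\subset\Omega$ imply $\mu(B_{r/c}(x))\ge c(r/c)^{d-1}$. Otherwise, rescaling the balls $B_{r/c}(x)$ to unit size and letting $c\to0$ contradicts Lemma 5. The first assertion follows at once. The second follows from (3) and Vitali's covering lemma. ∎

The next estimate says that there is little dissipation at levels which $u$ actually takes nearby. It is Kružkov's doubling of variables [K] with the dissipation term retained; compare [P].

**Lemma 7.** *Let $\omega$ be a smooth probability density supported in $B_r$, and let $\zeta\ge0$ be a test function supported at distance more than $r$ from $\partial\Omega$. Then*
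$$\iint\zeta(x)\omega(x-y)\,d\mu_{u(y)}(x)\,dy\le C\int|\nabla\zeta(x)|\operatorname{osc}_{B_r(x)}u\,dx+2G\int\zeta .$$

*Proof.* The field $H(x,y)=(A(u(x))-A(u(y)))\mathbf 1_{\{u(x)>u(y)\}}$ satisfies $\operatorname{div}_xH\le G-\mu_{u(y)}$ and $\operatorname{div}_yH\le G$. Test both inequalities with $\zeta(x)\omega(x-y)$ and add. The derivatives of $\omega$ cancel. ∎

## 3. A martingale lemma in degree six

Fix $\ell_0\in(0,1]$, $m>0$ and $\kappa\in(0,1)$. Let $I=[-\ell_0,\ell_0]$, and write $\|\cdot\|$ for the $C^3(I)$ norm. Let $(f_k)_{k\ge0}$ be random continuous probability densities on $I$ such that each $f_k(v)$ is a martingale, for a common filtration. Assume that $f_0$ is deterministic and $f_0\ge m$.

Given $\theta,\gamma>0$, put $\theta_k=\theta2^{-\kappa k}$ and $I_{-1}=I$. Let $I_k=[\alpha_k,\beta_k]$ be the component of $\{v\in I_{k-1}:f_k(v)\ge\theta_k\}$ containing $0$, or the empty set if there is none. Call $k$ *regular* if there are $P_k\in C^3(I)$ and a polynomial $p_k$ of degree at most $6$ with
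$$|f_k-P_k|\le\theta_k\ \text{ on }I_{k-1},\qquad\|P_k-p_k\|\le\gamma\|p_k\| .$$

**Lemma 8.** *There are $\ell,\pi_0>0$, depending only on $\ell_0$ and $m$, with the following property. If $\theta,\gamma$ are small in terms of $\ell_0,m,\kappa$, there is an event of probability at least $\pi_0$ on which, for every $k$,*
$$0,\dots,k\text{ are regular}\quad\Longrightarrow\quad I_k\supset W:=[-\ell,\ell].$$

*Proof.* Here $o(1)$ denotes a quantity that tends to zero uniformly as $\theta,\gamma\to0$.

**Constants.** If $j$ is regular and $|I_{j-1}|\ge\ell'$, then $\int_{I_{j-1}}|p_j|\le1+2\theta+2\gamma\|p_j\|$. For small $\gamma$, equivalence of norms gives $\|p_j\|\le K(\ell')$. Put $K_0=K(\ell_0/2)$.

Let $\lambda(p)$ be the coefficient of $v^6$ in $p$. Choose $b>0$ so that $b|\lambda(p)|\le m/8$ whenever $\deg p\le6$ and $\|p\|\le K_0$. Set
$$\Lambda(p)=p(0)-b\lambda(p).$$
Choose $\ell\le\ell_0/4$ with $2\ell K_0\le m/8$ and $4\ell^2\le b$. Choose a bounded function $\psi$, supported in $W$, with $\int\psi p=\Lambda(p)$ whenever $\deg p\le6$.

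**The event.** We may assume that $0$ is regular. The martingale $\int\psi f_k$ is bounded by $\|\psi\|_\infty$ and starts above $3m/4$. By optional stopping, with probability at least $2\pi_0:=m/(4\|\psi\|_\infty)$,
$$\int\psi f_k>m/2\quad\text{for all }k.\tag{8}$$
Put $h_i=\sum_{j\ge i}\theta_j^{1/2}=C\theta_i^{1/2}$. We also require, for every $i$ with $I_i\supset W$, that
$$\sup_{j\ge i}f_j(w)\le\theta_i^{-1/4}f_i(w)\quad\text{for }w\in\{\alpha_i+h_i,\ \alpha_i+2h_i,\ \beta_i-h_i,\ \beta_i-2h_i\}.\tag{9}$$
By the maximal inequality, conditional on time $i$, this fails with probability at most $4\sum\theta_i^{1/4}\le\pi_0$.

We argue by induction on the event where (8) and (9) hold. We have $I_0=I$. Suppose $0,\dots,k$ are regular and $I_{k-1}\supset W$. Then $\|P_j\|\le C$ and $\Lambda(p_j)\ge m/2-o(1)$ for all $j\le k$.

**Cuts leave approximate double zeros.** Call $j$ a *left cut* if $\alpha_j-\alpha_{j-1}>\theta_j^{1/2}$, and define right cuts symmetrically. Suppose $z\in I_{j-1}$ has distance at least $\theta_j^{1/2}$ from $\partial I_{j-1}$, and $f_j(z)\le\theta_j$. Since $P_j\ge-\theta_j$ on $I_{j-1}$, Taylor's formula gives
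$$|P_j(z)|\le2\theta_j,\qquad|P_j'(z)|\le C\theta_j^{1/2}.\tag{10}$$

Let $j\le k$, let $i$ be the last left cut before $j$, and put $w=\alpha_i+h_i$. Both $w$ and $w+h_i$ lie in $I_{j-1}$. By (10) at time $i$ with $z=\alpha_i$, we have $f_i\le C\theta_i$ at these two points. By (9), $|P_j|\le C\theta_i^{3/4}$ there. Hence
$$|P_j(w)|+|P_j'(w)|\le C\theta_i^{1/4}.\tag{11}$$
In the same way, a right cut before $j$ gives a point $w'\ge\ell/2$ with $|P_j(w')|+|P_j'(w')|=o(1)$.

**Claim.** *Let $j\le k$ and $z\in[-2\ell,0]$. Suppose $z>\alpha_{j-1}+\theta_j^{1/2}$ and $f_j(z)\le\theta_j$. Then there is a left cut before $j$, and the last one, $i$, satisfies $z\le\alpha_i+2\theta_i^{1/13}$.*

Suppose first that there is no left cut, or no right cut, before $j$. Then $|I_{j-1}|\ge\ell_0/2$, so $\|p_j\|\le K_0$ and
$$p_j(z)\ge\Lambda(p_j)-m/8-2\ell K_0\ge m/4-o(1).$$
This contradicts (10). So both $w$ and $w'$ exist.

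If the claim fails, then $z-w\ge\theta_i^{1/13}$. By (10) and (11), the divided differences of $P_j$ at the nodes $w,w,z,z$, of orders $0$ to $3$, are $O(\theta_i^{1/4-3/13})=o(1)$. Since $\|P_j-p_j\|=o(1)$, those of $p_j$ are $o(1)$ as well, and so are $p_j(w')$ and $p_j'(w')$. The point $w'$ has distance at least $\ell/2$ from $w$ and $z$. Hermite interpolation therefore gives, coefficientwise,
$$p_j(v)=\lambda(p_j)(v-w)^2(v-z)^2(v-w')^2+o(1).$$
As $p_j\ge-o(1)$ on $W$, we have $\lambda(p_j)\ge-o(1)$. As $(wzw')^2\le4\ell^2\le b$, it follows that
$$\Lambda(p_j)=\lambda(p_j)\big((wzw')^2-b\big)+o(1)\le o(1).$$
This contradiction proves the claim.

**Conclusion.** Apply the claim with $z=\alpha_j$ at each left cut $j<k$. Either $\alpha_j<-2\ell$, or $\alpha_j\le\alpha_i+2\theta_i^{1/13}$ for the preceding left cut $i$. Summing gives $\alpha_{k-1}\le-2\ell+o(1)$. The claim with $j=k$ now excludes any $z\in[-\ell,0]$ with $f_k(z)\le\theta_k$. The interval $[0,\ell]$ is symmetric, so $I_k\supset W$. ∎

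## 4. Two local results

Call an entropy solution *$\gamma$-normal* if it is defined on $B_8$ and
$$|u|\le2,\qquad G\le\gamma,\qquad\|A-A^0\|_{C^{d+3}([-3,3])}\le\gamma .$$
For small $\gamma$ the constants of Section 2 are uniform in this class. Let $L_{k,\delta}$ be the matrix with columns $a(k),\delta a'(k),\dots,\delta^{d-1}a^{(d-1)}(k)$. For the model flux,
$$a^0(k+\delta w)=L_{k,\delta}\,a^0(w).\tag{12}$$

The first result says that small dissipation improves the oscillation. It is essential that $c_1$ does not depend on $\varepsilon$.

**Lemma 9.** *There is $c_1=c_1(d)>0$ such that for every $\varepsilon\in(0,1/2]$ there is $c_0>0$ with the following property. Let $u$ be $c_0$-normal with $\mu(B_{1/2})\le c_0$. If $x\in B_{1/4}$ is a continuity point and $|u(x)-k|\le\varepsilon/2$, then*
$$|u-k|\le3\varepsilon/2\quad\text{a.e. on }x+c_1L_{k,\varepsilon}B_1\subset B_{1/2}.$$

*Proof.* By contradiction and Lemma 5, it suffices to treat a limit $U$ with flux $A^0$, and to show that $|U-k|\le\varepsilon$ on $x+2c_1L_{k,\varepsilon}B_1$.

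Fix $1>w_1>\dots>w_d>1/2$. By (12), each point $y$ of this ellipsoid satisfies $x-y=\sum t_ia^0(k+\varepsilon w_i)$ with $|t_i|\le C(d)c_1$. For small $c_1$ the corresponding path stays in $B_{1/3}$. If $U(y)>k+\varepsilon$, the path property gives $U(x)>k+\varepsilon/2$, which is false. For the lower bound, use a path from $x$ to $y$ with $w_i\in(-1,-1/2)$. ∎

The second result produces true shocks. Define
$$e(x,r)=r^{1-2d}\int_{B_r(x)}\mu_{u(y)}(B_r(x))\,dy .$$
For a normal solution, $z\in B_1$ and $r\le R\le1$, we have
$$\int_{B_R(z)}e(x,r)\,dx\le C\,rR^{d-1}\big((r/R)^s+R\big).\tag{13}$$
Indeed, take $\omega\ge cr^{-d}$ on $B_{2r}$, supported in $B_{3r}$, and a cutoff $\zeta=1$ on $B_{2R}(z)$, supported in $B_{3R}(z)$. By Fubini, the left side of (13) is at most $Cr$ times the left side of Lemma 7. Then apply Lemma 4(b) at scale $3R$.

**Proposition 10.** *Let $d\le6$. For every $c_0>0$ there are $\gamma,\ell,c_2>0$ such that every $\gamma$-normal solution with $\mu(B_{1/2})\ge c_0$ and $e(0,1)\le\gamma$ satisfies*
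$$\mu(B_1\cap\{[u]\ge\ell\})\ge c_2 .$$

*Proof.* **The martingale.** Put $\lambda_v=\sigma_v+G\,dx$, so that $\mu_v\le\lambda_v\le\mu_v+2G\,dx$. Let
$$r_k=2^{-k},\qquad x_k=\sum_{j=1}^k2^{-j}\xi_j,\qquad B^k=B_{r_k}(x_k),\qquad X_k(v)=\int\rho_{r_k}(y-x_k)\,d\lambda_v(y).$$
The balls $B^k$ are nested. Given the first $k$ steps, $x_\infty=\lim x_j$ has density $\rho_{r_k}(\cdot-x_k)$. Thus $X_k(v)$ is a nonnegative martingale. The function $r_kX_k$ is bounded and Lipschitz on $[-3,3]$, uniformly in $k$, and
$$r_kX_k'(v)=a(v)\cdot N_k(v),\qquad N_k(v)=-r_k\int\nabla\rho_{r_k}(y-x_k)\,\chi_v(y)\,dy.\tag{14}$$

Since $\mu(B_{1/2})\ge c_0$, we have $X_0\ge c$ on some interval $I=[v_0-\ell_0,v_0+\ell_0]\subset[-3,3]$, where $c,\ell_0$ depend only on $c_0$. Put
$$Z_k=\int_IX_k\,dv,\qquad f_k=X_k/Z_k .$$
Let $\mathbb Q$ be the law whose restriction to the first $k$ steps has density $Z_k/Z_0$. Under $\mathbb Q$, the $f_k$ form a martingale of probability densities on $I$, with $f_0\ge m(c_0)>0$. Since $B^k$ shrinks to $x_\infty$, the law of $x_\infty$ under $\mathbb Q$ is
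$$Z_0^{-1}\,\rho\int_I\lambda_v\,dv.\tag{15}$$

Use the notation of Section 3, centred at $v_0$, with $\kappa=s/24$. Let $\ell,\pi_0$ and the event $\mathcal E$ be given by Lemma 8. We will choose first $\theta$ and then $\gamma$ small. Let $T$ be the first $k$ for which
$$\text{(i)}\ \ r_kZ_k<\theta_k\qquad\text{or}\qquad\text{(ii)}\ \ e(x_k,r_k)>\theta_k^5 .$$
For small $\theta,\gamma$ we have $T\ge1$.

**Times before $T$ are regular.** Let $k<T$ and $v\in I_k$. Then $r_kX_k(v)\ge\theta_k^2$. Also $2Gr_k\le\theta_k^2/2$ if $\gamma$ is small. Hence
$$\mu_v(B^k)\ge c\,\theta_k^2\,r_k^{d-1}\qquad(v\in I_k).\tag{16}$$
Since (ii) fails at time $k$, this implies
$$|\{y\in B^k:u(y)\in I_k\}|\le C\theta_k^3r_k^d .$$
So for $j\in\{k,k+1\}$ the vector $N_j(v)$ varies by at most $C\theta_k^3$ on $I_k$. By (14), $r_jX_j$ is within $C\theta_k^3$ on $I_k$ of a function $c'+N\cdot A(v)$ with constant $c',N$.

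If $j<T$, division by $r_jZ_j\ge\theta_j$ makes the error at most $C\theta_j^2\le\theta_j$. Moreover $c'+N\cdot A$ has relative $C^3(I)$ distance at most $C\gamma$ from $c'+N\cdot A^0$, a polynomial of degree at most $d\le6$. Thus every $j<T$ is regular, with $C\gamma$ in place of $\gamma$.

By Lemma 8 and (16), on $\mathcal E$ we therefore have
$$\operatorname{osc}_{B^k}u\ge2\ell\quad\text{for all }k<T.\tag{17}$$

**Stopping is unlikely.** On $\mathcal E\cap\{T=k\}$, (17) gives $\operatorname{osc}_{B_{3r_k}(x_k)}u\ge2\ell$. Under the original law, $x_k$ has uniformly bounded density. By (7),
$$\mathbb Q\big(\mathcal E,\ T=k,\ \text{(i) holds}\big)\le\frac{\theta_k}{r_kZ_0}\,C(\ell)\,r_k\le C\theta_k .$$
Fix $\theta$ so small that these bounds sum to at most $\pi_0/4$.

For (ii), condition on time $j=\lfloor k/2\rfloor$. If $T>j$, then $Z_k/Z_j\le Cr_j/(r_k\theta_k)$. Under the original law, the conditional density of $x_k$ is at most $Cr_j^{-d}\mathbf 1_{B^j}$. Markov's inequality and (13) give
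$$\mathbb Q\big(T=k,\ \text{(ii) holds}\big)\le C\theta_k^{-6}\big((r_k/r_j)^s+r_j\big)\le C\theta^{-6}2^{-sk/4}.$$
Choose $k_0$ so that the sum over $k>k_0$ is at most $\pi_0/4$. Since $e(x_k,r_k)\le r_k^{1-2d}e(0,1)$, taking $\gamma$ small excludes (ii) for all $k\le k_0$.

Hence $\mathbb Q(\mathcal E,\,T=\infty)\ge\pi_0/2$. On this event $[u](x_\infty)\ge2\ell$, by (17). The set $B_1\cap\{[u]\ge\ell\}$ is Lebesgue null by (7), so $\lambda_v$ and $\mu_v$ agree on it. Formula (15) completes the proof. ∎

## 5. Proof of Theorem 1

By Corollary 6, it suffices to show that the continuity points are $\mu$-null. The formula for $\operatorname{div}q(u)$ then follows from $|\mu^\eta|\le C\mu$ and [DOW].

**Localization.** The Wronskian $\det(a,a',\dots,a^{(d-1)})$ has isolated zeros. Indeed, by (H), at each point the space of functions $\xi\cdot a$ has a basis with distinct finite orders of vanishing, and the Wronskian of such a basis vanishes to finite order.

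The measure $\mu_v$ vanishes near every continuity point with $u(x)\ne v$. By (2), the continuity points at which $u(x)$ is a zero of the Wronskian are therefore $\mu$-null. So we may fix a ball $O$ with $2O\Subset\Omega$, on which $u$ takes values in a compact interval free of these zeros. Let $E$ be the set of continuity points in $\frac12O$. We show that $\mu(E)=0$.

**Whitney ellipsoids.** Let $\delta$ be small and dyadic, and let $k\in\delta\mathbb Z$ lie within $\delta/2$ of that interval. Consider the open set
$$D_{k,\delta}=\{x\in O:\ k-2\delta<\underline u(x)\le\overline u(x)<k+2\delta\}.$$
For fixed $\delta$, each point lies in at most four such sets. Apply Whitney's covering lemma in the norm $|L_{k,\delta}^{-1}\cdot|$. It gives ellipsoids $Q=x_Q+\tau L_{k,\delta}B_1$, with dyadic $\tau=\tau_Q$, such that:

- the sets $\frac14Q$ cover $D_{k,\delta}$;
- the sets $8Q$ lie in $D_{k,\delta}$ and have overlap at most $C(d)$;
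- each point of $Q$ has distance at most $C_1\tau$ from the complement of $D_{k,\delta}$ in this norm, where $C_1=C_1(d)$.

Keep only those $Q$ for which $\frac14Q$ contains a point $x\in E$ with $|u(x)-k|\le\delta/2$.

With $L=L_{k,\delta}$, the function $\tilde u(y)=(u(x_Q+\tau Ly)-k)/\delta$ is an entropy solution on $B_8$ with $|\tilde u|\le2$. Its source is bounded by $\tau G/\delta$. Its flux is
$$\tilde A(v)=\delta^{-1}L^{-1}\big(A(k+\delta v)-A(k)\big),$$
which tends to $A^0$ smoothly as $\delta\to0$, uniformly in $k$. Put $n(Q)=\delta^2\tau^{d-1}|\det L|$. Under this change of variables, $\mu$ corresponds to $n(Q)\tilde\mu$, and $\mu_{k+\delta v}$ to $\delta^{-1}n(Q)\tilde\mu_v$. By (3),
$$\mu(Q)\le C(1+\tau/\delta)\,n(Q).\tag{18}$$

Fix a dyadic $\varepsilon\le\min(1/2,c_1/C_1)$. Take $c_0$ from Lemma 9, and then $\gamma\le c_0$, $\ell$ and $c_2$ from Proposition 10. Call $Q$ *long* if $\tau>\delta^{3/2}$. For small $\delta$, every other $Q$ gives a $\gamma$-normal $\tilde u$ and satisfies $\mu(Q)\le Cn(Q)$. Such a $Q$ is called:

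- *crossing* if $\tilde e(0,1)>\gamma$;
- a *shock* if it is not crossing and $\tilde\mu(B_{1/2})\ge c_0$;
- *quiet* otherwise.

We claim that, summing over all small $\delta$ and all $k$,
$$\sum_{Q\text{ not quiet}}\mu(Q)<\infty.\tag{19}$$

**Long ellipsoids.** By (18), $\mu(Q)\le C\delta^{1/2}|Q|$. The sum for fixed $\delta$ is at most $C\delta^{1/2}$, which is summable.

**Shocks.** Proposition 10 gives $c_2n(Q)\le\mu(Q\cap\{\ell\delta\le[u]\le4\delta\})$. These sets have bounded overlap as $\delta$, $k$ and $Q$ all vary. So the total is at most $C\mu(O)$.

**Crossing ellipsoids.** Fix $\delta$ and $\tau\le\delta^{3/2}$, and put $R=\tau^{s/2}$. Let $U_k$ be the Euclidean $R$-neighbourhood of the union of the retained ellipsoids with parameters $(k,\delta,\tau)$. A crossing ellipsoid satisfies
$$n(Q)\le\frac{C\delta}{\gamma|Q|}\int_Q\mu_{u(y)}(Q)\,dy .$$
Apply Lemma 7 with $\omega\ge c/|Q|$ on $2\tau LB_1$, supported in $B_{C\tau}$. Take $\zeta=1$ on the ellipsoids, supported in $U_k$, with $|\nabla\zeta|\le C/R$. By Lemma 4(b), the crossing ellipsoids with these parameters satisfy
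$$\sum n(Q)\le C\delta\,\big(\tau^s/R+|U_k|\big).$$

If $z\in U_k$, then $B_{2R}(z)$ contains a point $x\in E$ with $|u(x)-k|\le\delta/2$. It also contains a point of $O\setminus D_{k,\delta}$. So the interval between the essential bounds of $u$ on $B_{2R}(z)$ has length at least $\delta$ and comes within $\delta/2$ of $k$. It follows that
$$\sum_k\delta\,\mathbf 1_{U_k}(z)\le3\operatorname{osc}_{B_{2R}(z)}u,\qquad\text{and so}\qquad\sum_k\delta|U_k|\le CR^s .$$
There are at most $C/\delta$ values of $k$. The sum over $k$ is therefore at most $C\tau^{s^2/2}$. This is summable over dyadic $\tau\le\delta^{3/2}$ and dyadic $\delta$, which proves (19).

**Conclusion.** By Borel–Cantelli, $\mu$-a.e. $x\in E$ lies only in quiet ellipsoids once $\delta$ is small. Suppose such an $x$ exists. Let $k(\delta)\in\delta\mathbb Z$ be nearest to $u(x)$. Let $t(\delta)>0$ be the distance from $x$ to the complement of $D_{k(\delta),\delta}$, in the corresponding norm. Choose $Q$ in that cover with $x\in\frac14Q$. Since $Q$ is quiet,
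$$t(\delta)\le C_1\tau_Q\le C_1\delta^{3/2}.\tag{20}$$

Apply Lemma 9 to $\tilde u$ at the level $k'=(k(\varepsilon\delta)-k(\delta))/\delta$. The matrix associated with $\tilde A$ is $\tilde L_{k',\varepsilon}=L_{k(\delta),\delta}^{-1}L_{k(\varepsilon\delta),\varepsilon\delta}$. So the lemma gives
$$t(\varepsilon\delta)\ge c_1\tau_Q\ge\varepsilon\,t(\delta).$$
Thus $t(\varepsilon^j\delta)\ge\varepsilon^jt(\delta)$ for all $j$. This contradicts (20) for large $j$. Hence $\mu(E)=0$. ∎

## 6. The counterexamples

From now on $A=A^0$, and we reuse letters for new small parameters.

A *cell* is a bounded open set $\mathcal C$ on which $u=\alpha$ for $N\cdot x<c$ and $u=\beta$ for $N\cdot x>c$, where $\alpha<\beta$. We normalize $|N|$ to be the area of the interface. The *profile* of the cell is
$$P(v)=N\cdot(A(v)-A(\beta)).$$
The map $N\mapsto P$ is a linear bijection onto the polynomials of degree at most $d$ vanishing at $\beta$. We require $P(\alpha)=0$, which is the Rankine–Hugoniot condition. Then $\sigma_v(\mathcal C)=P(v)\mathbf 1_{[\alpha,\beta]}(v)$.

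Call $P$ *admissible* if $P\ge0$ on $[\alpha,\beta]$ with simple zeros at $\alpha$ and $\beta$. Call it *strict* if in addition $P>0$ on $(\alpha,\beta)$.

A *modification* changes $u$ in a compact subset of $\mathcal C$. The result must be an entropy solution with arbitrarily small source in $L^\infty$ and with values arbitrarily close to $[\alpha,\beta]$. It *produces* a profile $P'$ if the result contains finitely many cells, with disjoint closures inside $\mathcal C$, whose profiles are $t_jP'$ with $t_j>0$ and $\sum t_j$ arbitrarily close to $1$.

For admissible $P$, choose linear coordinates $(y,z)$ with interface $\{z=0\}$ and $\partial_z=a(\alpha)\cdot\nabla$. Write $A=(A^y,A^z)$. After discarding an arbitrarily small part of the interface, we may work separately in finitely many cylinders $V\times(-b,b)$, with $V$ a ball. Let $\zeta(z)$ be a cutoff on $(-b,b)$, equal to $1$ near $0$.

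A jump across $z=\varphi(y)$, from $\alpha'$ below to $\beta'>\alpha'$ above, is an entropy shock exactly when
$$R_y(\alpha')=R_y(\beta')\le R_y(v)\ \text{ on }[\alpha',\beta'],\qquad R_y:=A^z-\nabla\varphi(y)\cdot A^y.\tag{21}$$
Away from the shocks, the source is $g=a(u)\cdot\nabla u$.

### Two modifications

The first is a lamination, as in convex integration, applied to the shock surface.

**Lemma 11 (wrinkling).** *If $P=P_1+P_2$ is strict and $P_1,P_2$ are admissible on $[\alpha,\beta]$, there is a modification producing both $P_1$ and $P_2$.*

*Proof.* The normal of $P_i$ is a positive multiple of $(-\xi_i,1)$, where $t_1\xi_1+t_2\xi_2=0$ and $t_i=P_i'(\alpha)/P'(\alpha)$. If $\xi_1=0$, simply subdivide the cell. Otherwise let $0\le h\le1$ be a periodic sawtooth with gradients $\xi_1,\xi_2$ on slabs of volume fractions $t_1,t_2$.

Fix a small $\gamma$ and let $V_\gamma=\{y:\operatorname{dist}(y,V^c)>\gamma\}$. For $\lambda\to0$ put
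$$\varphi_0(y)=\lambda\min\{h(y/\lambda),\ \gamma^{-1}\operatorname{dist}(y,V_\gamma^c)\},$$
and let $\varphi$ be its mollification at scale $\gamma\lambda$. With constants depending on $\gamma$,
$$\nabla\varphi\in\operatorname{conv}(\{\xi_1,\xi_2\}\cup B_{C\lambda}),\qquad|\nabla^2\varphi|\le C/\lambda .$$

Both $\xi_i$ are orthogonal to $A^y(\beta)-A^y(\alpha)$. So $R_y(\alpha)-R_y(\beta)$ is the mollification of a function of size $O(\lambda)$, and it has gradient $O(1)$. Since $R_y'(\alpha)=1$, the equation $R_y(\alpha(y))=R_y(\beta)$ has a smooth solution with $\alpha(y)-\alpha=O(\lambda)$ and $\nabla\alpha(y)=O(1)$.

The inequality in (21) holds near $\alpha$, because $R_y'>0$ in a fixed neighbourhood of $\alpha$. On the rest of $[\alpha,\beta]$, the inequality $R_y\ge R_y(\beta)$ holds for the slopes $\xi_1,\xi_2$. It holds for slopes in $B_{C\lambda}$ because $P$ is strict. It therefore holds on their convex hull.

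Set $u=\beta$ above the graph of $\varphi$, and $u=\alpha+(\alpha(y)-\alpha)\zeta(z)$ below it. Below the graph,
$$g=\partial_zu+(a(u)-a(\alpha))\cdot\nabla u=O(\lambda).$$
On a fraction $t_i-O(\gamma)$ of $V$ we have $\nabla\varphi=\xi_i$ locally, and there $\alpha(y)=\alpha$. These parts give the required cells. ∎

**Lemma 12 (splitting).** *Let $P$ be admissible with a single interior zero $c$, and $P''(c)>0$. There is a modification producing two strict profiles of the form $P-\mathrm{const}$. The constants are arbitrarily small, and the two intervals are arbitrarily close to $[\alpha,c]$ and $[c,\beta]$.*

*Proof.* Take $\omega\in C_c^\infty(V;[0,1])$, equal to $1$ on most of $V$. Take a smooth $\Theta:[-1,1]\to[-1,1]$, equal to $\pm1$ near $\pm1$. In the lens $|z|<\lambda\omega(y)^2$ put
$$u=c+M\lambda\omega\,\Theta\big(z/(\lambda\omega^2)\big),$$
where $M$ is a large fixed constant and $\lambda\to0$. In the lens $a^z(u)=O(\lambda\omega)$, $\partial_zu=O(1/\omega)$ and $\nabla_yu=O(\lambda)$. Thus $\nabla u$ is integrable and $g=O(\lambda)$.

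On the two faces of the lens, $R_y^\pm=A^z+O(\lambda\omega)$ in $C^2$, and the inner traces are $c_\pm=c\pm M\lambda\omega$. Since $P''(c)>0$, for large $M$ we have $\pm(R_y^\pm)'(c_\pm)>0$ wherever $\omega>0$.

Define the outer traces by $R_y^+(\beta(y))=R_y^+(c_+)$ and $R_y^-(\alpha(y))=R_y^-(c_-)$. Because $\alpha$ and $\beta$ are simple zeros, $\alpha(y)-\alpha$ and $\beta(y)-\beta$ are $O(\lambda)$ in $C^1$, and they vanish where $\omega=0$. Condition (21) holds by convexity near $c$, by monotonicity near $\alpha$ and $\beta$, and by positivity of $P$ elsewhere.

Extend the outer traces using $\zeta(z)$ as before, which costs a source $O(\lambda)$. The region where $\omega=1$ gives the required cells. ∎

### Endless splitting in degree seven

For small $s>0$ consider the polynomials
$$v^2(v-s)^2(1-v)^2\,l(v),\qquad l\not\equiv0\text{ affine and nonincreasing},\quad l(1+s^2)\ge0.\tag{22}$$
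Let $\mathcal G_s[\alpha,\beta]$ consist of their transplants under affine bijections $[0,1]\to[\alpha,\beta]$, of either orientation. Define $\mathcal F_s[\alpha,\beta]$ in the same way, using bijections $[s,1]\to[\alpha,\beta]$. An element of $\mathcal F_s$ is positive inside its interval. At the endpoints it has double zeros with positive second derivative.

**Lemma 13.** *Let $s$ be small and $s'=s-7s^2$. Every element of $\mathcal F_s[\alpha,\beta]$ is a sum of two elements of $\mathcal G_{s'}[\alpha,\beta]$ with distinct interior zeros.*

*Proof.* Work on $[s,1]$. Put
$$t=s'(1-s)=s-8s^2+O(s^3),\qquad e=s'^2(1-s)=s^2-15s^3+O(s^4),$$
and $c_1=s+t$, $c_2=1-t$, $\Delta=c_2-c_1$. Then
$$v^2l(v)=(v-c_1)^2l_1(v)+(c_2-v)^2l_2(v),$$
where
$$l_1=\frac{c_2^2}{\Delta^2}\Big[l(v)-\frac{2c_1\,l(c_2)}{c_2\Delta}(v-c_2)\Big],\qquad l_2=\frac{c_1^2}{\Delta^2}\Big[l(v)+\frac{2c_2\,l(c_1)}{c_1\Delta}(v-c_1)\Big].$$
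Indeed, both sides are cubics that agree to first order at $c_1$ and $c_2$. After multiplying by $(v-s)^2(1-v)^2$, it remains to check that $l_1$ is nonincreasing with $l_1(1+e)\ge0$, and that $l_2$ is nondecreasing with $l_2(s-e)\ge0$.

Clearly $l_1$ is nonincreasing. The inequality $l_1(1+e)\ge0$ follows from
$$\frac{l(1+e)}{l(c_2)}\ge\frac{s^2-e}{s^2+t}=15s^2+O(s^3),\qquad\frac{2c_1(t+e)}{c_2\Delta}=4s^2+O(s^3).$$
The function $l_2$ is nondecreasing because $|l'|\le l(c_1)/(1-c_1)$. Finally, $l_2(s-e)\ge0$ because $l(s-e)\ge l(c_1)$ and
$$\frac{2c_2(t+e)}{c_1\Delta}=1-s+O(s^2)<1 .\qquad∎$$

### Proof of Theorem 2

Fix a small $s_0$ and let $s_{k+1}=s_k-7s_k^2$. Then $\sum s_k=\infty$ and $\sum s_k^5<\infty$. We construct entropy solutions $u_k$ with finite families of *active* cells. Each active cell of generation $k$ has profile $Q+D$ on its interval, with $Q\in\mathcal F_{s_k}$ and $D$ strict. Since $d\ge7$, we can start with a planar shock and one such cell.

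In an active cell, write $Q=Q_1+Q_2$ by Lemma 13, with interior zeros $c_1,c_2$. For small $\delta>0$ put
$$P_i=Q_i+\delta(v-\alpha)(\beta-v)(v-c_i)^2 .$$
Each $P_i$ is admissible. Both $P_1+P_2$ and $Q+D-P_1-P_2$ are strict. Two applications of Lemma 11 produce $P_1$ and $P_2$. Split each of these by Lemma 12, and declare active the resulting cells with the longer interval $[\alpha',\beta']$.

We check the inductive hypothesis. Up to a positive factor, the new profile $P'$ is strict and arbitrarily close to $Q_i$. Let $Q'\in\mathcal F_{s_{k+1}}[\alpha',\beta']$ be the transplant of $Q_i$ from its longer subinterval. Fix $\gamma=s_{k+1}^5$. The polynomial $P'-(1-\gamma)Q'$ vanishes at $\alpha'$ and $\beta'$, has the same slopes there as $P'$, and is arbitrarily close to $\gamma Q'$ in $C^2$. It is therefore strict, so $(1-\gamma)Q'$ can serve as the new $Q$.

By (22), the discarded short interval carries a fraction $O(s_{k+1}^5)$ of $\int Q_i$. Hence the sum $m_k$ of the integrals $\int Q$ over active cells can be made to satisfy $m_{k+1}\ge(1-Cs_{k+1}^5)m_k$. So $\inf m_k>0$.

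We can also arrange the following at step $k$:

- the intervals of states shrink by a factor at most $1-s_{k+1}/2$;
- new values stay within $2^{-k}$ of the old interval;
- the union $K_k$ of the active cells satisfies $\overline{K_{k+1}}\subset K_k$ and $|K_k|\to0$;
- all sources are bounded by $\varepsilon$.

The sources do not accumulate, because each modification takes place where the previous source vanishes.

Put $K=\bigcap K_k$, a compact null set. Off $K$, both $u_k$ and its source are eventually constant in $k$. So the limit $u$ is an entropy solution with $\|g\|_\infty\le\varepsilon$. Its oscillation on cells of generation $k$ tends to zero, because $\sum s_k=\infty$. Thus every point of $K$ is a continuity point. By (2) and (3), $\mu(B_r(x))\le Cr^{d-1}\operatorname{osc}_{B_r(x)}u$ for $r\le1$, so $K\cap J=\emptyset$.

Finally, $u-u_k$ is compactly supported in $K_k$. Hence
$$\mu(K_k)=\sum\int(Q+D)+\int_{K_k}ug\ \ge\ m_k-C|K_k| .$$
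Letting $k\to\infty$ gives $\mu(K)>0$. ∎

### Proof of Theorem 3

We use piecewise constant functions and cubic profiles $P=(v-\alpha)(\beta-v)l(v)$, with $l$ affine and positive on $[\alpha,\beta]$. Start with a planar shock and one such cell $\mathcal C_0$.

At step $k$ let $s_k=1/(k+4)$, $\delta_k=\beta-\alpha$, $c_1=\alpha+s_k\delta_k$ and $c_2=\beta-s_k\delta_k$. The identity
$$l(v)=\frac{l(c_2)(v-c_1)+l(c_1)(c_2-v)}{c_2-c_1}$$
splits $P=P_1+P_2$. On $[\alpha,\beta]$ we have
$$|P_1|+|P_2|\le P+Cs_k^2\,\delta_k^{-1}\int_\alpha^\beta P.\tag{23}$$

Take the $z$-axis along $A(\frac{\alpha+\beta}2)-A(\beta)$, on which the normals of both $P_i$ are positive. Replace the interface by the graph of a cut-off sawtooth $\varphi_0$ with these two normals, as in Lemma 11, without changing the states. On the flat parts of type $i$, insert lenses as in Lemma 12, filled with the constant $c_i$.

Declare active the resulting cells with states $(c_1,\beta)$ or $(\alpha,c_2)$. Their profiles have the original form, and all their intervals have length $\delta_{k+1}=(1-s_k)\delta_k$. The discarded parts of $P_1,P_2$ are negative. So the sum $m_k$ of the integrals of the active profiles can be kept bounded below by a positive constant.

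Apart from an arbitrarily small area, all new interfaces are planar pieces of type $1$ or $2$ that satisfy the Rankine–Hugoniot condition. Hence, in each old cell, the new mass of $|\sigma_v|$ is at most $(|P_1|+|P_2|)(v)\mathbf 1_{[\alpha,\beta]}(v)$ plus an error that is arbitrarily small, uniformly in $v$.

Let $\Sigma_k=\sup_v|\sigma_v|(\mathcal C_0)$ at step $k$. The active cells whose interval contains a given $v$ satisfy $\sum\int P\le2\delta_k\Sigma_k$. By (23),
$$\Sigma_{k+1}\le(1+Cs_k^2)\Sigma_k+2^{-k},$$
so $\Sigma_k$ is bounded.

Define the limit $u$ and the compact set $K$ as before. By lower semicontinuity, $\sup_v|\sigma_v|(\mathcal C_0)<\infty$ for $u$. Since $\sigma_v=-\operatorname{div}A(u)$ for $v<\inf u$, it follows that $u$ is a quasi-solution. It is continuous at each point of $K$, because $\delta_k\to0$. For the quadratic entropy, $-\operatorname{div}q(u)(K_k)=m_k$, and so $-\operatorname{div}q(u)(K)>0$. The two traces agree at continuity points, so by [DOW] none of this production lies on the jump set. ∎
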